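\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,xspace}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\filter}{\textsc{Filter}\xspace}
\newcommand{\excess}{\textsc{Excess}\xspace}
\newcommand{\blocks}{\textsc{Blocks}\xspace}
\newcommand{\scf}{\textsc{SCF}\xspace}

\begin{document}

\title{The Optimal Tradeoff Between Machines and Throughput in Online Deadline Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Machines Versus Throughput in Online Deadline Scheduling}
\institute{}
\maketitle

\begin{abstract}
Jobs with sizes and deadlines arrive online and are scheduled preemptively on identical unit-speed machines. We show that $\Theta(m\log\log(1/\eps))$ machines are necessary and sufficient to complete a $1-\eps$ fraction of the number of jobs that an optimal offline schedule completes on $m$ machines. The algorithm is deterministic and assumes nothing about the jobs, and the lower bound holds for randomized algorithms. For jobs of low laxity, $O(m)$ machines suffice to match the optimum with no loss at all, however overloaded the instance is. As a special case we obtain an $O(1)$-competitive algorithm for online machine minimization.
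\end{abstract}

\section{Introduction}\label{sec_intro}

This paper determines how many machines an online scheduler needs in order to meet almost as many deadlines as a scheduler that has $m$ machines and knows the future.

\begin{definition}[Throughput Maximization]
An instance is a set $J$ of $n$ jobs. Job $j$ has a \emph{release time} $r_j\ge0$, a \emph{size} $x_j>0$ and a \emph{deadline} $d_j\ge r_j+x_j$, all revealed at time $r_j$. A machine runs one job at a time at unit speed, and a job runs on one machine at a time. Preemption and migration are free. Job $j$ is \emph{completed} if it runs for $x_j$ time units in its \emph{window} $I_j=[r_j,d_j)$. The goal is to complete as many jobs as possible.
\end{definition}

The \emph{laxity} of $j$ is $\ell_j=|I_j|-x_j$. A set of jobs is \emph{$m$-feasible} if some schedule on $m$ machines completes all of it, and $\Opt(J,m)$ is a largest $m$-feasible subset of $J$.

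Two kinds of guarantee are known for unit-speed machines and arbitrary laxities. Moseley, Pruhs, Stein and Zhou~\cite{MPSZ}, building on~\cite{KP03}, complete $\Omega(|\Opt(J,m)|)$ jobs on $m>1$ machines. The fraction is a small constant. Giving their algorithm more machines does not improve this guarantee, because the optimum need not grow with the number of machines. Algorithms for \emph{online machine minimization}, on the other hand, complete every job, but only if $J$ is $m$-feasible. The best known bound there is $O(m\log\log m)$ machines~\cite{IMPS}, and the question whether $O(m)$ suffice goes back to Phillips, Stein, Torng and Wein~\cite{PSTW}.

Both are instances of one question, raised by Chen, Megow and Schewior~\cite{CMS14}: how does the throughput that can be guaranteed online depend on the number of machines? To our knowledge, it was open whether $O(m)$ machines suffice to complete even half as many jobs as $\Opt(J,m)$.

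\subsection{Our Results}

We answer this question up to a constant factor in the number of machines. Let $P$ be the ratio of the largest to the smallest size. Logarithms are to base $2$. A job has \emph{low laxity} if $\ell_j\le15x_j$, and \emph{high laxity} otherwise.

\begin{thm}\label{thm_main}
For every $m\ge1$ and $\eps\in(0,1/4]$ there is a deterministic online algorithm on $O(m\log\log(1/\eps))$ machines that completes at least $(1-\eps)|\Opt(J,m)|$ jobs of every instance $J$. It completes at least $|\Opt(J,m)|$ jobs if any one of the following holds:
\begin{enumerate}[(i)]
\item every job has low laxity;
\item $J$ is $m$-feasible;
\item $n\le m/\eps$ or $P\le1/\eps$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm_lower}
Let $m,k\ge1$ be integers and let $\eps_k=2^{-2^{4k+2}}$. For every randomized online algorithm on $km$ machines there is an instance $J$ with $n\le m/\eps_k$ and $P\le1/\eps_k$ on which it completes fewer than $(1-\eps_k)|\Opt(J,m)|$ jobs in expectation.
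\end{thm}

Thus, once $k$ exceeds an absolute constant, the best fraction of $|\Opt(J,m)|$ that can be guaranteed on $km$ machines is
\[
1-2^{-2^{\Theta(k)}},
\]
for every $m$, with or without randomization. The two theorems also determine the number of machines needed to match the optimum exactly, given a bound on $n/m$ or on $P$. See Table~\ref{table}.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Fraction of $|\Opt(J,m)|$ & Instances & Earlier work & This paper\\
\hline\hline
$\Omega(1)$ & all & $m$, if $m>1$~\cite{MPSZ} & \\ \hline
$1-\eps$ & all & & $\Theta(m\log\log(1/\eps))$\\ \hline
$1$ & all & & $\Theta(m\log\log\min\{n/m,P\})$\\ \hline
$1$ & low laxity & & $O(m)$\\ \hline
$1$ & $m$-feasible & $O(m\log\log m)$~\cite{IMPS} & $O(m)$\\ \hline
\end{tabular}
\medskip
\caption{Number of unit-speed machines needed online. Arguments of $\log\log$ are taken to be at least $4$.}
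\label{table}
\end{table}

Low-laxity jobs are the difficult ones in \cite{KP03,MPSZ,IMPS}, and most of our work concerns them too. Yet they cause none of the loss. For them we prove the following stronger statement.

\begin{thm}\label{thm_low}
For every $m\ge1$ and $\delta\in(0,1]$ there is a deterministic online algorithm on $O(m/\delta)$ machines with the following property. On every instance $J$ of low-laxity jobs, the set $A$ of completed jobs satisfies
\[
|O\setminus A|\le\delta\,|A\setminus O|\qquad\text{for every $m$-feasible }O\subseteq J .
\]
\end{thm}

Two consequences follow. The first settles the question from~\cite{PSTW}.

\begin{cor}\label{cor_mm}
Online machine minimization has a deterministic $O(1)$-competitive algorithm.
\end{cor}

\begin{cor}\label{cor_weighted}
If jobs have weights in $[1,W]$, then a deterministic online algorithm on $O(m(\log W+\log\log(1/\eps)))$ machines completes at least a $1-\eps$ fraction of the largest weight of an $m$-feasible set.
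\end{cor}

The hidden constants are absolute. We have not tried to optimize them, and we do not consider running time.

\subsection{Scheduling Policies}\label{sec_policies}

We write $|T|$ for the length of a set $T$ of times, and $z^+=\max\{z,0\}$. A policy may select a job that is already completed, in which case the machine idles. Two policies may work on the same jobs on separate machines. Each keeps its own records, and a job runs whenever at least one of them selects it. A job that either policy would complete alone is then completed.

We use the standard one-third trick. For $\alpha\in\{0,1/3\}$, the \emph{cells} of \emph{grid} $\alpha$ are those intervals
\[
\bigl[\,2^q(i+(-1)^q\alpha),\ 2^q(i+1+(-1)^q\alpha)\,\bigr),\qquad q,i\in\mathbb Z,
\]
that meet $[0,\infty)$. Every cell is one half of a cell of the same grid, its parent, and any two cells have a common ancestor. So each grid is an infinite tree. The cells of grid $0$ are the \emph{dyadic intervals}.

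Given a job $j$, choose $q$ with $3|I_j|\le2^q<6|I_j|$. The endpoints of the cells of length $2^q$ in the two grids are at least $2^q/3$ apart, so at most one of them is interior to $I_j$. Hence one of the grids has a cell $v_j\supseteq I_j$ with $|v_j|<6|I_j|$.

\subsection{Algorithms and Technical Overview}\label{sec_algs}

As in~\cite{MPSZ}, low-laxity and high-laxity jobs go to separate machines. Jobs of laxity zero are handled by a known algorithm for interval scheduling. The other low-laxity jobs are split in two according to the grid of $v_j$. Each part passes through \filter, which discards some jobs, and is scheduled by \excess, which aborts some more. High-laxity jobs are handled by \blocks. We fix
\[
\mu=2^{14}m,\qquad M=\lceil14\mu/\delta\rceil,\qquad H=2^{13}M .
\]

\subsubsection{\filter}

Fix a grid, and consider the jobs with $0<\ell_j\le15x_j$ assigned to it. Let $\lambda_j$ be the power of two with $\ell_j/8<\lambda_j\le\ell_j/4$. Let $a_j$ be the first endpoint of a cell of length $\lambda_j$ with $a_j\ge r_j$, and let $\tilde I_j=[a_j,d_j)$.

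\begin{definition}[Shadow]
The \emph{shadow} $S_j$ of job $j$ is the set of cells $u\subseteq v_j$ such that $|u|\ge\lambda_j$ and $u\cap\tilde I_j\ne\emptyset$.
\end{definition}

If $u\in S_j$, then every cell between $u$ and $v_j$ is in $S_j$. So a shadow is a finite subtree of the grid. It records the places and scales at which $j$ needs a machine.

\filter maintains a set $X$ of jobs and a set of \emph{cut} edges of the tree, both initially empty. The components of the tree without the cut edges are the \emph{regions}. Removing an edge from a region splits the region into the two \emph{sides} of that edge. A \emph{batch} is a set of $M$ jobs of $X$ whose shadows have a common cell. A region or side is \emph{heavy} if it contains all the shadows of some batch. To \emph{discard} a job is to exclude it from $X$ permanently. When a job $j$ is released, \filter does the following.
\begin{enumerate}[a)]
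\item If $S_j$ contains a cut edge (that is, both of its ends), discard $j$. Otherwise add $j$ to $X$.
\item While some edge of a region has two heavy sides, cut that edge and discard the jobs whose shadows contain it.
\item While some cell $u$ lies in the shadows of more than $4M$ jobs of $X$, form four groups from these jobs: the $M$ with smallest $|v_i|$, the $M$ with largest $\lambda_i$, the $M$ with largest $a_i$, and the $M$ with smallest $d_i$. Discard a job whose shadow contains $u$ and which is in none of the groups.
\end{enumerate}
Ties are broken arbitrarily. Step b) terminates because each cut increases the number of heavy regions. A job leaves $X$ only by being discarded. In particular, $X$ does not depend on the schedule, and it may contain jobs whose deadlines have passed. Let $X_t$ be the set after all releases up to and including time $t$ have been handled. By step c),
\begin{equation}\label{eq_sparse}
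\text{every cell lies in the shadows of at most $4M$ jobs of $X_t$.}
\end{equation}

\subsubsection{\excess}

This policy uses $2H$ machines. Order the jobs by increasing $a_j$, breaking ties by decreasing $|v_j|$ and then arbitrarily. The words \emph{earlier} and \emph{later}, applied to jobs, refer to this order. Job $j$ is \emph{active} at time $t$ if $t\in\tilde I_j$, $j\in X_t$, and $j$ has not been aborted at or before $t$. The times at which $j$ is active form a half-open interval starting at $a_j$, possibly empty.

For a set $F$ of jobs, let $N_F(s)$ be the number of its jobs that are active at time $s$, and let $\lambda(F)=\sum_{i\in F}\lambda_i$. For an integer $h\ge0$ and a time $t\ge a_j$, define
\begin{align*}
\Phi_j(F,h,t)&=\int_{a_j}^t\bigl(N_F(s)+H-h\bigr)^+ds-\lambda(F),\\
G_j(h,t)&=\max\{\Phi_j(F,h,t): F\text{ is a set of jobs later than }j\},\\
\Delta_j(h,t)&=G_j(h,t)-G_j(h+1,t).
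\end{align*}
Informally, $G_j(h,t)$ measures by how much the jobs later than $j$ have so far overflowed $h-H$ machines, if each job $i$ may wait for time $\lambda_i$. A job that has not been active before $t$ is in no maximizer, so $G_j(h,t)$ is known at time $t$.

\begin{definition}[\excess]
At time $t$, set $h=0$. Scan the jobs $j\in X_t$ with $t\in\tilde I_j$ that were not aborted before $t$, from the latest to the earliest.
\begin{itemize}
\item If $\Delta_j(h,t)<\lambda_j$, then $j$ \emph{waits}.
\item If $\Delta_j(h,t)\ge\lambda_j$ and $h<2H$, then $j$ \emph{runs} and $h$ increases by one.
\item If $\Delta_j(h,t)\ge\lambda_j$ and $h=2H$, then $j$ is \emph{aborted}.
\end{itemize}
\end{definition}

\subsubsection{\blocks}

The \emph{core} $D_j$ of a high-laxity job is a longest dyadic interval in $I_j$. We have $|D_j|>|I_j|/4$, and hence $x_j<|D_j|/4$. The \emph{class} of $j$ is $c_j=\lceil\log x_j\rceil$. The \emph{volume} of a set of jobs is its total size. The policy \scf (shortest core first) runs, at time $t$, as many unfinished jobs with $t\in D_j$ as it has machines, preferring shorter cores. Let
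\[
B=21m,\qquad L=\lceil\log(2/\eps)\rceil,\qquad K=\lceil12(B+1)\log(L+1)\rceil .
\]
A \emph{block} is a set of classes $\{bL+1,\dots,bL+L\}$ with $b\in\mathbb Z$. \blocks uses $2K+m$ machines and works as follows.
\begin{enumerate}[a)]
\item Consider each job at the start of its core, breaking ties by increasing class. \emph{Admit} $j$ if, for every dyadic $v\supseteq D_j$, the previously admitted jobs with core inside $v$ and class at most $c_j$ have volume less than $B|v|$.
\item For each block, simulate \scf on $K$ machines on the admitted jobs of that block, with all sizes doubled.
\item Among the jobs currently running in the simulations, run the $2K$ smallest. The others are \emph{denied}.
\item A job \emph{starves} when the total time for which it has been denied reaches $x_j$. Each of the first $m$ jobs to starve gets its own machine, on which it runs whenever it is denied afterwards.
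\end{enumerate}

\subsubsection{Analysis Sketch}

Let $O$ be an $m$-feasible set. We pay for the low-laxity jobs of $O$ that we lose with the jobs outside $O$ that we keep.
\begin{itemize}
\item Section~\ref{sec_structure} shows that the shadows of $O$ cover each cell $O(m)$ times. So most jobs of a batch lie outside $O$.
\item Section~\ref{sec_filter} shows that each region keeps a batch, and that $O(1)$ cells per region hit the shadows of all discarded jobs.
\item Section~\ref{sec_excess} shows, by a potential argument, that no job waits too long. It then shows that every abort is caused by many jobs outside $O$. These jobs may themselves be discarded later, so we cannot always charge the abort to them. In that case we charge it to the hitting cells.
\item Section~\ref{sec_blocks} shows that $L$ classes together overload an interval by a factor of only $O(\log L)$. Interference between blocks costs a $2^{1-L}$ fraction of the jobs. This is the source of the double logarithm, and Section~\ref{sec_lower} shows that it cannot be avoided.
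\end{itemize}
Section~\ref{sec_final} assembles the pieces.

\subsection{Related Work}

Most work on overloaded instances uses faster machines or assumes that all jobs have slack~\cite{KP00,LMNY,EMS}. For weighted jobs on one machine, with ratio $\xi$ between the largest and smallest weight per unit size, speed $O(\log\xi)$ suffices to match the optimum~\cite{LT01}, and constant speed suffices for tight deadlines~\cite{KLNT}. Chrobak et al.~\cite{CENS} showed that speed $\Omega(\log\log\xi)$ is necessary in general, even if partly processed jobs earn partial credit. Theorem~\ref{thm_lower} is an adaptation of their lower bound, with a heavy job replaced by many small unweighted jobs. Upper bounds for faster machines do not carry over to our setting, since extra speed gives every job laxity proportional to its size and extra machines do not.

For machine minimization, the competitive ratio went from $O(\log P)$~\cite{PSTW} to $O(\log m)$~\cite{CMS18}, $O(\log m/\log\log m)$~\cite{AC18} and $O(\log\log m)$~\cite{IMPS}. Constant ratios were known for laminar and for agreeable windows~\cite{CMS18}. The recent paper~\cite{Energy} shows that a constant ratio is possible if and only if one is possible for online minimum-energy scheduling with wake-up costs.

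Several of our ingredients have precedents. Scanning the jobs from the latest to the earliest, and deciding on each according to the number already running, is the scheme of Chen, Megow and Schewior~\cite{CMS18}. They divide each laxity into fixed budgets, where we use the functions $G_j$. Load bounds for reduced laxities similar to Lemma~\ref{lem_load} appear in \cite{CMS18,IMPS}, and its proof is the classical covering argument for the maximal function. Keeping both small jobs and jobs of large laxity is the idea behind the pair of algorithms in \cite{KP03,MPSZ}. The regions of \filter are modeled on the windows that Cabello and P\'erez-Lantero~\cite{CPL} use to select disjoint intervals from a stream; see also~\cite{EHR}.

\section{Structure of Feasible Sets}\label{sec_structure}

This section collects everything we need to know about the offline schedule.

\begin{lem}\label{lem_load}
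Let $O$ be an $m$-feasible set of low-laxity jobs and let $T$ be a finite union of bounded intervals. Then
\[
\sum_{j\in O:\ |T\cap I_j|\ge\ell_j/8}|T\cap I_j|\ \le\ 512\,m\,|T| .
\]
\end{lem}
\begin{proof}
Let $T'$ be the union of all bounded open intervals $Q$ with $|T\cap Q|>|Q|/16$. It contains all but finitely many points of $T$. A compact subset of $T'$ has a finite cover by such intervals, and a minimal such cover contains each point at most twice. Hence $|T'|\le32|T|$.

We claim that $|T'\cap I|\ge\min\{|I|,16|T\cap I|\}$ for every bounded open interval $I$. This is clear if $I\subseteq T'$. Otherwise each component $C$ of $T'\cap I$ has an endpoint outside $T'$. Then $|T\cap C|\le|C|/16$, since otherwise a slight enlargement of $C$ would put that endpoint in $T'$. Summing over $C$ proves the claim.

In a schedule that completes $O$, each job $j$ in the sum therefore runs during $T'$ for time at least
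\[
|T'\cap I_j|-\ell_j\ \ge\ \min\{x_j,\,8|T\cap I_j|\}\ \ge\ |T\cap I_j|/16,
\]
where we used $x_j\ge|I_j|/16$. The total work done during $T'$ is at most $32m|T|$. \qed
\end{proof}

\begin{lem}\label{lem_struct}
Let $O$ be an $m$-feasible set of jobs with $0<\ell_j\le15x_j$, all assigned to the same grid.
\begin{enumerate}[(a)]
\item For every $F\subseteq O$ and every finite union $T$ of bounded intervals, $\sum_{j\in F}|T\cap I_j|\le\lambda(F)+\mu|T|$.
\item Every cell lies in the shadows of at most $\mu$ jobs of $O$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from Lemma~\ref{lem_load}, since a job missing from that sum has $|T\cap I_j|<\ell_j/8<\lambda_j$. For (b), let $T$ be the cell $u$ extended by $|u|$ on both sides. If $u\in S_j$, then $|T\cap I_j|\ge\min\{|u|,|I_j|\}$. This is at least $\lambda_j>\ell_j/8$, and it is at least $|u|/6$ because $|u|\le|v_j|<6|I_j|$. By Lemma~\ref{lem_load} there are at most $6\cdot512\cdot3m\le\mu$ such jobs. \qed
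\end{proof}

\begin{lem}\label{lem_core}
In an $m$-feasible set of high-laxity jobs, those with core inside a dyadic interval $v$ have volume at most $7m|v|$.
\end{lem}
\begin{proof}
Since $|I_j|<4|D_j|$, their windows lie in $v$ extended by $3|v|$ on both sides. \qed
\end{proof}

\section{\filter Discards Few Jobs of any Feasible Set}\label{sec_filter}

In this section and the next, all jobs satisfy $0<\ell_j\le15x_j$ and are assigned to one grid. We fix an $m$-feasible set $O$ of them. Let $X^*$ be the final value of $X$, and call
\[
\sigma=|X^*\setminus O|
\]
the \emph{surplus}. Steps a) and b) ensure that the shadow of each job in $X$ lies in a single region. The four groups in step c) are chosen to give the next lemma.

\begin{lem}\label{lem_heavy}
Suppose step c) discards $j$, and let $Q$ be a region or a side with $S_j\subseteq Q$. Then $Q$ is heavy immediately afterwards.
\end{lem}
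\begin{proof}
Let $u\in S_j$ be the cell considered in step c), and let $R$ be its region. Each of the four groups is a batch whose shadows contain $u$ and so lie in $R$. This settles the case $Q=R$.

Otherwise $Q$ is a side of an edge of $R$. Let $w$ be the end of that edge outside $Q$. As $w\notin S_j$, at least one of the following holds:
\[
w\not\subseteq v_j,\qquad |w|<\lambda_j,\qquad w\subseteq(-\infty,a_j),\qquad w\subseteq[d_j,\infty).
\]
The jobs $i$ of the four groups satisfy, respectively,
\[
v_i\subseteq v_j,\qquad \lambda_i\ge\lambda_j,\qquad a_i\ge a_j,\qquad d_i\le d_j .
\]
(For the first group, note that $v_i$ and $v_j$ both contain $u$ and so are nested.) Hence there is a group in which no shadow contains $w$. These shadows are connected, lie in $R$ and contain $u\in Q$, so they lie in $Q$. \qed
\end{proof}

Discarding a job whose shadow is not contained in $Q$ cannot affect whether $Q$ is heavy. Consequently, \emph{a heavy region stays heavy until it is cut, and so does each heavy side within it}.

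\begin{lem}\label{lem_hit}
There is a set $Z$ of at most $6\sigma/M$ cells that meets the shadow of every discarded job. In particular, $|O\setminus X^*|\le6\mu\sigma/M$.
\end{lem}
\begin{proof}
Assume that some job is discarded, as otherwise $Z=\emptyset$ works. Let $c$ be the final number of regions. A region created by a cut is heavy when it is created. If there is no cut, then step c) discards a job, and the whole tree is then heavy. So all final regions are heavy. By Lemma~\ref{lem_struct}(b), a batch has at least $M-\mu\ge M/2$ jobs outside $O$. Hence $\sigma\ge cM/2$.

There are $c-1$ cut edges. Put one end of each into $Z$. This takes care of the jobs discarded in steps a) and b).

A total of $2c-1$ regions ever exist. Fix one of them, $R$, and consider the jobs with shadow in $R$ that step c) discards while $R$ is a region. We claim that their shadows intersect pairwise. Suppose that $i$ is discarded before $j$ and $S_i\cap S_j=\emptyset$. Then some edge of $R$ has $S_i$ on one side and $S_j$ on the other. By Lemma~\ref{lem_heavy}, the first side is heavy from the moment $i$ is discarded, so both sides are heavy just after $j$ is discarded. But no edge has two heavy sides when step c) begins, and discarding jobs creates no heavy side. This proves the claim.

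Finitely many pairwise intersecting subtrees of a tree have a common vertex. Put such a cell into $Z$ for each $R$. Then $|Z|\le3c\le6\sigma/M$. The last statement follows from Lemma~\ref{lem_struct}(b). \qed
\end{proof}

\section{\excess Completes Most Jobs that \filter Keeps}\label{sec_excess}

We prove two lemmas about \excess.

\begin{lem}\label{lem_wait}
Every job $j$ waits for a total time of at most $3\lambda_j$. Hence every job of $X^*$ that is not aborted is completed.
\end{lem}

\begin{lem}\label{lem_abort}
Let $E\subseteq X^*$ be a set of aborted jobs such that every cell lies in the shadows of at most $b$ jobs of $E$. Then $|E|\le b\sigma/(8M)$.
\end{lem}

Together with the previous section they give the guarantee for one grid.

\begin{thm}\label{thm_grid}
The set $A$ of jobs completed by \filter and \excess satisfies $|O\setminus A|\le\delta|A\setminus O|$.
\end{thm}
\begin{proof}
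By \eqref{eq_sparse} and Lemma~\ref{lem_abort} with $b=4M$, at most $\sigma/2$ jobs of $X^*$ are aborted. So $|A\setminus O|\ge\sigma/2$ by Lemma~\ref{lem_wait}. By Lemma~\ref{lem_struct}(b) and Lemma~\ref{lem_abort} with $b=\mu$, at most $\mu\sigma/M$ jobs of $X^*\cap O$ are aborted. With Lemma~\ref{lem_hit}, this gives $|O\setminus A|\le7\mu\sigma/M\le\delta\sigma/2$. \qed
\end{proof}

\subsection{Proof of Lemma~\ref{lem_wait}}

Since $z\mapsto z^+$ is convex, the gain in $\Phi_j(F,h,t)$ from adding a fixed set of new jobs to $F$ is nondecreasing in $F$ and nonincreasing in $h$. That is, for all $F,F'$ and $h\le h'$,
\begin{equation}\label{eq_super}
\Phi_j(F\cup F',h,t)-\Phi_j(F,h,t)\ \ge\ \Phi_j(F',h',t)-\Phi_j(F\cap F',h',t).
\end{equation}
If $F$ is a maximizer for $G_j(h,t)$ and $F'$ is one for $G_j(h',t)$, then \eqref{eq_super} shows that $F\cup F'$ is a maximizer for $G_j(h,t)$. So there is a maximizer $F_j(h,t)$ that contains all the others, and
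\begin{equation}\label{eq_nested}
F_j(h',t)\subseteq F_j(h,t)\qquad\text{for }h\le h'.
\end{equation}

As a function of $t$, $G_j(h,t)$ is a maximum of finitely many continuous piecewise linear functions. Its right derivative is the largest right derivative among the maximizers, which is
\[
\rho_j(h,t)=\bigl(N_{F_j(h,t)}(t)+H-h\bigr)^+ .
\]
By \eqref{eq_nested}, $\rho_j(h,t)\ge\rho_j(h+1,t)$. Hence $\Delta_j(h,t)$ is continuous and nondecreasing in $t$, starting from $\Delta_j(h,a_j)=0$. Also, $G_j(h,t)$ is a maximum of convex functions of $h$, so $\Delta_j(h,t)$ is nonincreasing in $h$.

In particular, each test ``$\Delta_j(h,t)\ge\lambda_j$'' changes its value at most once, from false to true. So \excess is well defined, and its schedule is constant on each of finitely many half-open intervals.

\begin{lem}\label{lem_invariant}
Suppose that $j$ is active at time $t$ and exactly $h$ jobs later than $j$ run at time $t$. Then all $h$ of them belong to $F_j(h,t)$.
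\end{lem}
\begin{proof}
We use induction on $h$, the case $h=0$ being trivial, and we omit $t$ from the notation. Let $i$ be the earliest of the $h$ jobs. By induction, $F_i(h-1)$ contains the other $h-1$. Job $i$ is active throughout $[a_i,t]$, and neither $i$ nor any later job is active before $a_i$. So, with $\gamma=(a_i-a_j)(H-h)^+$, every set $F$ of jobs later than $i$ satisfies
\[
\Phi_j(F,h)=\gamma+\Phi_i(F,h),\qquad
\Phi_j(F\cup\{i\},h)=\gamma+\Phi_i(F,h-1)-\lambda_i .
\]
Since $i$ runs, $G_i(h-1)-\lambda_i\ge G_i(h)$. Therefore $F'=F_i(h-1)\cup\{i\}$ maximizes $\Phi_j(\cdot,h)$ among the sets that contain no job earlier than $i$. In particular $\Phi_j(F',h)\ge\Phi_j(F_j(h)\cap F',h)$. By \eqref{eq_super}, $F_j(h)\cup F'$ is a maximizer for $G_j(h)$, so $F'\subseteq F_j(h)$. \qed
\end{proof}

Now fix $j$ and consider the potential
\[
\Psi(t)=\sum_{g=0}^{3H-1}\min\{\lambda_j,\Delta_j(g,t)\}.
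\]
It is nondecreasing and lies between $0$ and $3H\lambda_j$. Suppose that $j$ waits at time $t$ while $h\le2H$ later jobs run. Then $\Delta_j(g,t)<\lambda_j$ for all $g\ge h$. Keeping only the terms $g=h,\dots,h+H-1$, which telescope, we see that the right derivative of $\Psi$ is at least $\rho_j(h,t)-\rho_j(h+H,t)$.

Let $N=N_{F_j(h,t)}(t)$. Lemma~\ref{lem_invariant} gives $N\ge h$. Hence $\rho_j(h,t)=N+H-h$, while $\rho_j(h+H,t)\le N-h$ by \eqref{eq_nested}. So $\Psi$ grows at rate at least $H$ whenever $j$ waits, and $j$ waits for time at most $3\lambda_j$.

A job of $X^*$ that is not aborted is active throughout $\tilde I_j$. It runs for time at least $|\tilde I_j|-3\lambda_j\ge|I_j|-4\lambda_j\ge x_j$. This proves Lemma~\ref{lem_wait}.

\subsection{Proof of Lemma~\ref{lem_abort}}

We first show that the jobs of $O$ cannot cause an abort by themselves.

\begin{lem}\label{lem_witness}
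For each aborted job $j$ there is a set $U_j\subseteq\tilde I_j$ with $|U_j|=\lambda_j/2$ such that, at every time in $U_j$, at least $H/2$ active jobs are later than $j$ and outside $O$.
\end{lem}
\begin{proof}
Let $j$ be aborted at time $t$. Put $F=F_j(2H,t)$ and $T=\{s\in[a_j,t):N_F(s)>H\}$. Then
\[
|T|=\Phi_j(F,2H,t)-\Phi_j(F,2H+1,t)\ \ge\ \Delta_j(2H,t)\ \ge\ \lambda_j .
\]
Compare $F$ with $F\setminus O$. For $h=2H$, the integrands of $\Phi_j$ for both sets vanish outside $T$. Since $F$ is a maximizer,
\[
\lambda(F\cap O)\le\int_T\Bigl(N_F-H-(N_{F\setminus O}-H)^+\Bigr)
=\int_T\Bigl(N_{F\cap O}-(H-N_{F\setminus O})^+\Bigr).
\]
Lemma~\ref{lem_struct}(a) gives $\int_TN_{F\cap O}\le\lambda(F\cap O)+\mu|T|$. Therefore
\[
\int_T(H-N_{F\setminus O})^+\le\mu|T|\le H|T|/4 .
\]
So $N_{F\setminus O}\ge H/2$ on at least half of $T$, and we choose $U_j$ inside that part. \qed
\end{proof}

Next we move the blame from jobs to cells. Take $Z$ from Lemma~\ref{lem_hit}, and let $Z'$ consist of $Z$ and the lowest common ancestors of all pairs of cells in $Z$. As in any rooted tree, $|Z'|\le2|Z|$. Give each cell $y$ the weight
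\[
\omega(y)=|\{i\in X^*\setminus O:v_i=y\}|+4M\cdot\mathbf 1[y\in Z'] .
\]
The total weight is at most $\sigma+4M\cdot12\sigma/M=49\sigma$.

\begin{lem}\label{lem_weight}
If $j$ is aborted and $s\in U_j$, then $\sum_{y:\ s\in y\subseteq v_j}\omega(y)\ge H/4$.
\end{lem}
\begin{proof}
Consider the at least $H/2$ jobs $i\notin O$ that are later than $j$ and active at time $s$. They all belong to $X_s$, so \eqref{eq_sparse} applies to them. The cells $v_i$ and $v_j$ all contain $s$ and so form a chain. We divide the jobs into three kinds.

\emph{Jobs with $v_i\supsetneq v_j$.} By the tie-breaking rule, $a_j<a_i\le s$. So $a_i$ is interior to $v_j$. Since $a_i$ is an endpoint of a cell of length $\lambda_i$, this forces $\lambda_i<|v_j|$. Thus $v_j\in S_i$, and there are at most $4M$ such jobs.

\emph{Jobs with $v_i\subseteq v_j$ and $i\in X^*$.} Each contributes $1$ to the first term of $\omega(v_i)$, and $s\in v_i\subseteq v_j$.

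\emph{Jobs with $v_i\subseteq v_j$ that are eventually discarded.} Choose $z_i\in S_i\cap Z$ for each of them, and let $i_0$ be one with the shortest cell $v_{i_0}$. If $\lambda_i\le|v_{i_0}|$, then $v_{i_0}\in S_i$, which happens for at most $4M$ jobs. Otherwise let $y\in Z'$ be the lowest common ancestor of $z_i$ and $z_{i_0}$. Both cells lie in $v_i$, so $z_i\subseteq y\subseteq v_i$ and hence $y\in S_i$. Moreover, $y$ meets $v_{i_0}$ and $|y|\ge\lambda_i>|v_{i_0}|$, so $y\supseteq v_{i_0}$. Thus $S_i$ contains a cell $y\in Z'$ with $s\in y\subseteq v_j$. Each such cell serves at most $4M$ jobs, which is the second term of $\omega(y)$.

The sum is therefore at least $H/2-8M\ge H/4$. \qed
\end{proof}

We finish with a charging argument. For $j\in E$, let $f_j(y)=|y\cap U_j|/|U_j|$ if $y\subseteq v_j$, and let $f_j(y)=0$ otherwise. Averaging Lemma~\ref{lem_weight} over $s\in U_j$ gives
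\begin{equation}\label{eq_charge}
\sum_y\omega(y)f_j(y)\ge H/4 .
\end{equation}
Fix $y$ and consider the jobs $j\in E$ with $f_j(y)>0$. If $\lambda_j\le|y|$, then $y\in S_j$. There are at most $b$ such jobs, each with $f_j(y)\le1$. If $\lambda_j=2^q|y|$ with $q\ge1$, then the ancestor of $y$ of length $2^q|y|$ is in $S_j$. For each $q$ there are at most $b$ such jobs, each with $f_j(y)\le2^{1-q}$. Hence $\sum_{j\in E}f_j(y)\le3b$.

Summing \eqref{eq_charge} over $E$ now gives $|E|H/4\le3b\cdot49\sigma$. As $H=2^{13}M$, we get $|E|\le b\sigma/(8M)$. This proves Lemma~\ref{lem_abort}.

\section{\blocks is Nearly Optimal for High-Laxity Jobs}\label{sec_blocks}

\begin{thm}\label{thm_high}
On an instance $J$ of high-laxity jobs, \blocks completes at least $(1-\eps)|\Opt(J,m)|$ jobs. If $n\le m/\eps$ or $P\le1/\eps$, it completes at least $|\Opt(J,m)|$ jobs.
\end{thm}

Let $O=\Opt(J,m)$ and let $Y$ be the set of admitted jobs. We show that $Y$ is large, that each simulation completes its jobs, and that few jobs starve.

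\begin{lem}\label{lem_admit}
$|Y|\ge|O|$.
\end{lem}
\begin{proof}
For $c\in\mathbb Z$, call a dyadic interval $v$ \emph{$c$-full} if the jobs of $Y$ with core inside $v$ and class at most $c$ have volume at least $B|v|$. The $c$-full intervals have bounded length, and the maximal ones are disjoint. Let $\Lambda_c$ be the total length of the maximal ones.

The core of a rejected job of class at most $c$ lies in a $c$-full interval. By Lemma~\ref{lem_core}, the jobs of $O\setminus Y$ of class at most $c$ have volume at most $7m\Lambda_c$. By the same lemma, the jobs of $Y\setminus O$ of class at most $c$ have volume at least $(B-7m)\Lambda_c=14m\Lambda_c$.

Multiply these bounds by $2^{-c}$ and sum over $c$. A job $j$ contributes $x_j2^{1-c_j}\in(1,2]$ to the resulting sum of volumes. Hence
\[
|O\setminus Y|\ \le\ 7m\sum_c2^{-c}\Lambda_c\ \le\ |Y\setminus O| ,
\]
which is equivalent to the claim. \qed
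\end{proof}

The admission rule ignores jobs of larger class, so $Y$ need not be $O(m)$-feasible. The next lemma bounds the overload.

\begin{lem}\label{lem_volume}
Let $u$ be a dyadic interval and let $\mathcal C$ be a set of $q$ classes. The admitted jobs with core inside $u$ and class in $\mathcal C$ have volume at most $3(B+1)|u|\log(q+1)$.
\end{lem}
\begin{proof}
We use induction on $q$, the case $q=0$ being trivial. In this proof, all jobs are admitted and have core inside $u$ and class in $\mathcal C$. If the last job admitted from some set has the largest class in that set, then the set has volume at most $(B+1)|u|$, by the admission rule for $v=u$. This applies to the jobs of a single class, and also to the jobs whose core equals $u$.

Let $u_1$ and $u_2$ be the left and right halves of $u$. Call a job \emph{early} if its core equals $u$ or lies in $u_1$. Early jobs are considered before all jobs with core inside $u_2$. Let $c\in\mathcal C$ be the largest class such that the early jobs of class less than $c$ have volume less than $B|u|$. The smallest class qualifies, so $c$ exists. If $c$ is not the largest class of $\mathcal C$, then the early jobs of class at most $c$ have volume at least $B|u|$. In either case, no job of class greater than $c$ has its core inside $u_2$. So every job is in one of five sets:
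\begin{enumerate}
\item the jobs of class $c$;
\item the jobs with core $u$;
\item the early jobs of class less than $c$;
\item the jobs of class greater than $c$ with core inside $u_1$;
\item the jobs of class less than $c$ with core inside $u_2$.
\end{enumerate}
The first three have total volume at most $3(B+1)|u|$. The last two involve $q_1$ and $q_2$ classes, where $(q_1+1)+(q_2+1)=q+1$. By induction and concavity, their total volume is at most
\[
3(B+1)\frac{|u|}2\bigl(\log(q_1+1)+\log(q_2+1)\bigr)\le3(B+1)|u|\bigl(\log(q+1)-1\bigr).
\]
Adding the two bounds proves the lemma. \qed
\end{proof}

\begin{lem}\label{lem_scf}
Suppose that each job $j$ needs at most $|D_j|/2$ units of work, and that for every dyadic $v$ the jobs with core inside $v$ need at most $\kappa|v|/2$ units in total. Then \scf on $\kappa$ machines completes every job within its core.
\end{lem}
\begin{proof}
If $j$ is unfinished and does not run at a time in $D_j$, then $\kappa$ jobs with cores inside $D_j$ run. This can happen for time at most $|D_j|/2$. \qed
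\end{proof}

\begin{proof}[of Theorem~\ref{thm_high}]
By Lemma~\ref{lem_volume} and the choice of $K$, the jobs of each block, with doubled sizes, satisfy Lemma~\ref{lem_scf} with $\kappa=K$. So each $j\in Y$ runs in its simulation for exactly $2x_j$ time units within $D_j$. It is therefore completed unless it starves and gets no machine in step d).

Fix a time, and let $x_{(1)}\le x_{(2)}\le\cdots$ be the sizes of the jobs running in the simulations. Each block supplies at most $K$ of them, so any $2K+1$ consecutive entries come from at least three blocks. Hence $x_{(i+2K)}>2^Lx_{(i)}$ whenever both exist. It follows that
\[
\sum_{i>2K}\frac1{x_{(i)}}\le2^{-L}\sum_{i\ge1}\frac1{x_{(i)}} .
\]
Integrate over time. Each starved job contributes at least $1$ on the left, and each job of $Y$ contributes exactly $2^{1-L}\le\eps$ on the right. So at most $\eps|Y|$ jobs starve, and at least $(1-\eps)|Y|\ge(1-\eps)|O|$ jobs are completed.

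If $n\le m/\eps$, then at most $m$ jobs starve. If $P\le1/\eps<2^L$, then $x_{(2K+1)}$ never exists, so no job is ever denied. In both cases all of $Y$ is completed. \qed
\end{proof}

\section{The Double Logarithm is Necessary}\label{sec_lower}

\begin{proof}[of Theorem~\ref{thm_lower}]
Let $d=4k$, and consider the $2^d-1$ dyadic intervals $u\subseteq[0,1)$ of length greater than $2^{-d}$. Number them $i(u)=1,2,\dots$ by increasing right endpoint, putting shorter intervals first in case of ties. For each $u$, create $n_u=m8^{i(u)}$ jobs with window $u$ and size $|u|/(2\cdot8^{i(u)})$. These jobs have volume $m|u|/2$, and $m$ machines can complete them in either half of $u$. The whole instance has fewer than $m8^{2^d}\le m/\eps_k$ jobs, and $P\le2^d8^{2^d}\le1/\eps_k$.

Run the algorithm on this instance, and let $p_u$ be the expected fraction of the jobs of $u$ that it completes. It does at most $km$ units of work in $[0,1)$, so $\sum_up_u|u|\le2k$. Since $\sum_u|u|=4k$, there is a $u$ with $p_u\le1/2$.

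Let $J$ consist of the jobs released strictly before the right endpoint of $u$. Until that time the algorithm cannot distinguish $J$ from the whole instance. So on $J$ it also completes at most $n_u/2$ jobs of $u$ in expectation. The other jobs of $J$ belong to intervals numbered before $u$, which have fewer than $n_u/7$ jobs in total, or to proper ancestors of $u$. Let $n'$ be the number of jobs of the proper ancestors. As $n_u\ge8m$, the expected number of completed jobs is at most
\[
n'+n_u/2+n_u/7\le n'+n_u-m .
\]
An offline schedule can run the jobs of $u$ in $u$, and the jobs of each proper ancestor $v$ in the half of $v$ that does not contain $u$. These intervals are disjoint, so $|\Opt(J,m)|\ge n'+n_u$. The algorithm thus falls short by at least $m>\eps_k|\Opt(J,m)|$. \qed
\end{proof}

\section{Putting it all together}\label{sec_final}

For jobs of laxity zero we use a theorem of Faigle and Nawijn~\cite{FN}; see also~\cite{CL}. Consider the online rule that starts each job at its release and, if there are then more running jobs than machines, drops one with the latest deadline. On any number of machines, this rule completes a largest feasible set of zero-laxity jobs.

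\begin{proof}[of Theorem~\ref{thm_low}]
Split the jobs into those of laxity zero, the remaining jobs of grid $0$, and the remaining jobs of grid $1/3$. It suffices to prove the inequality for each part. For the last two parts it is Theorem~\ref{thm_grid}, and each of them uses $2H=O(m/\delta)$ machines.

On the first part, run the rule above on $M\ge m/\delta$ machines, and restrict $A$ and $O$ to this part. Keep the jobs of $A\setminus O$ on the $M-m$ machines that complete the most of them, and schedule $O$ on the other $m$ machines. By the optimality of $A$,
\[
|A|\ge|O|+(1-m/M)|A\setminus O| .
\]
Since $|A|-|O|=|A\setminus O|-|O\setminus A|$, this gives $|O\setminus A|\le(m/M)|A\setminus O|\le\delta|A\setminus O|$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm_main}]
Let $J_{lo}$ and $J_{hi}$ be the low- and high-laxity jobs. On $J_{lo}$, run the algorithm of Theorem~\ref{thm_low} with $\delta=1$. It uses $O(m)$ machines and completes at least $|\Opt(J_{lo},m)|$ jobs. On $J_{hi}$, run \blocks on $2K+m=O(m\log\log(1/\eps))$ machines. Alongside it, as in Section~\ref{sec_policies}, run \scf on all of $J_{hi}$ on $14m$ further machines. If $J_{hi}$ is $m$-feasible, then \scf completes all of it, by Lemmas~\ref{lem_core} and~\ref{lem_scf}. All claims now follow from Theorem~\ref{thm_high} and the inequality $|\Opt(J,m)|\le|\Opt(J_{lo},m)|+|\Opt(J_{hi},m)|$. \qed
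\end{proof}

\begin{proof}[of Corollary~\ref{cor_mm}]
By Theorem~\ref{thm_main}(ii) with $\eps=1/4$, every $m$-feasible instance can be completed online on $O(m)$ machines if $m$ is known. By a doubling argument, knowledge of $m$ can be dropped at the cost of a factor $4$ in the competitive ratio~\cite{CMS18,IMPS}. \qed
\end{proof}

\begin{proof}[of Corollary~\ref{cor_weighted}]
Let $w_j$ be the weight of $j$. Group the low-laxity jobs by $\lfloor\log w_j\rfloor$, and apply Theorem~\ref{thm_low} with $\delta=1/2$ to each group on its own $O(m)$ machines. Within a group, $A\setminus O$ then weighs at least as much as $O\setminus A$.

For high-laxity jobs, run \blocks with $x_j/w_j$ in place of $x_j$ in the definition of classes and in the order used in step c). Lemma~\ref{lem_volume} is unaffected. In Lemma~\ref{lem_admit}, job $j$ now contributes an amount in $(w_j,2w_j]$, so $Y$ weighs at least as much as any $m$-feasible set. In the proof of Theorem~\ref{thm_high}, integrating $w_j/x_j$ in place of $1/x_j$ shows that the starved jobs carry at most an $\eps$ fraction of the weight of $Y$. \qed
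\end{proof}

\end{document}
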